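\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{mainThm}{Theorem}
\newtheorem{Conj}{Conjecture}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[subsubsection]{Remark}
\newtheorem{Assump}[subsubsection]{Assumption}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
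\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\Ft}{\widetilde{F}}
\newcommand{\rhob}{\overline{\rho}}
\newcommand{\sigb}{\overline{\sigma}}
\newcommand{\rb}{\overline{r}}
\setlist[enumerate]{label=(\arabic*)}

\begin{document}

\title[Torsion Jacquet--Langlands over CM fields]{A torsion Jacquet--Langlands correspondence for $\GL_n$ over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Torsion classes, Jacquet--Langlands correspondence, Shimura varieties}

\begin{abstract}
We transfer systems of Hecke eigenvalues in mod $p$ cohomology between $\GL_n$ and its inner forms, in every rank and without assuming that they lift to characteristic zero. The result applies over CM fields of large degree, to algebras with an involution of the second kind and to systems with large Galois image. It proves the torsion Jacquet--Langlands conjecture for Hecke eigenvalues in these cases. The proof passes through the middle cohomology of unitary Shimura varieties. Its main step shows that, in suitable weights, the boundary cannot vanish at an Eisenstein maximal ideal, because the Galois action would then produce too many Cohen--Macaulay modules.
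\end{abstract}
\maketitle

\section{Introduction}
This paper compares the mod $p$ cohomology of the locally symmetric spaces attached to $\GL_n$ and to its inner forms over a CM field. The main result (Theorem \ref{JL}) is a Jacquet--Langlands correspondence for the systems of Hecke eigenvalues in this cohomology. It rests on a second result (Theorem \ref{boundary}): a cusp form on a unitary Shimura variety whose residual Galois representation looks like that of a boundary class forces such a class to exist.

\subsection{The conjecture of Calegari and Venkatesh}
Let $D$ be a central simple algebra of degree $n\ge2$ over a number field $F$. A compact open subgroup $K$ of the finite adelic points of $D^\times$ defines a locally symmetric space
\[
X_K^D=D^\times\backslash (D\otimes_F\mathbb{A}_F)^\times/\,\mathbb{R}_{>0}K_\infty K,
\]
where $K_\infty$ is a maximal compact subgroup at infinity. The Jacquet--Langlands correspondence \cite{BR} compares the complex cohomology of these spaces as $D$ varies. It is proved with the trace formula, which does not see torsion classes. Calegari and Venkatesh \cite{CV} proposed that the correspondence extends to torsion. They work with $n=2$ over a field with one complex place, and they compare the orders of the torsion groups by means of analytic torsion. That method does not give information on individual Hecke eigenvalues. For Hecke eigenvalues, and in general rank, the expected statement is as follows.

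\begin{Conj}[Torsion Jacquet--Langlands]\label{conj}
A system of Hecke eigenvalues occurring in $H^\bullet(X^D_K,\Fbar)$ also occurs in the mod $p$ cohomology of a locally symmetric space for $\GL_n/F$.
\end{Conj}

From now on $F$ is a CM field with maximal totally real subfield $F^+$, complex conjugation $c$ and Galois closure $\Ft$ over $\QQ$. We put $f=[F^+:\QQ]$. The following assumption is in force throughout.

\begin{Assump}\label{standing}
We have $f>n^2$, and $f$ is even if $n=2$. The prime $p>n^2f+1$ is unramified in $F$, and every place of $F^+$ above $p$ splits in $F$.
\end{Assump}

We call $D$ \emph{admissible} if it is split above $p$ and has an involution of the second kind. The latter means that $D$ is split at the places $v=v^c$ and that $\operatorname{inv}_vD+\operatorname{inv}_{v^c}D=0$ at the others. For such $D$, every system of eigenvalues has a Galois representation $\rhob:G_F\to\GL_n(\Fbar)$ attached to it (Proposition \ref{galois}). We say that $\rhob$ is \emph{automorphic for $D^\times$} if it arises from $H^\bullet(X^D_K,\Fbar)$ for some neat $K$ that is maximal at $p$.

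We say that $\rhob$ has \emph{large image} if there is a finite field $\FF_0$ such that, in some basis, $\rhob(G_F)\subset\Fbar^\times\GL_n(\FF_0)$ and the image of $G_{\Ft}$ under the product of the $2f$ conjugates of $\rhob$ contains $\SL_n(\FF_0)^{2f}$. Such a representation is not conjugate self-dual up to twist.

\begin{mainThm}\label{JL}
Let $D$ be admissible and let $\rhob:G_F\to\GL_n(\Fbar)$ have large image.
\begin{enumerate}
\item If $\rhob$ is automorphic for $D^\times$, then it is automorphic for $\GL_n$. Thus Conjecture \ref{conj} holds for the corresponding system of eigenvalues.
\item Suppose that $\rhob$ is automorphic for $\GL_n$, and that $\rhob|_{G_{F_v}}$ has only scalar endomorphisms for each place $v$ at which $D$ ramifies. Then $\rhob$ is automorphic for $D^\times$.
\end{enumerate}
\end{mainThm}

\begin{Rem}
We know of no earlier result of this kind for $n\ge3$. The theorem falls short of the full conjecture in several ways. It excludes fields of small degree, among them the imaginary quadratic fields of \cite{CV}. It does not control the level away from $p$. Finally, the local condition in (2) is a residual form of square-integrability that we do not expect to be necessary.
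\end{Rem}

\begin{Rem}
We use the stable trace formula \cite{Arthur} and its consequences for unitary groups \cite{Mok,KMSW,Shin}. Our results inherit their dependence on the general twisted weighted fundamental lemma. We also quote a vanishing theorem and a congruence relation from the preprints \cite{YZ} and \cite{DHKZ}.
\end{Rem}

\subsection{Cusp forms and the boundary}
The group $D^\times$ is a Levi subgroup of a unitary group $U_D$ of signature $(n,n)$ at each real place, whose Shimura varieties $Y_\KK$ have dimension $d=n^2f$. Following Scholze \cite{Scholze} and \cite{ACC}, a torsion class for $D^\times$ is congruent to a cusp form on $U_D$. This cusp form can be moved to another inner form by the trace formula. The difficulty is to return from the new cusp form to a torsion class on the Levi subgroup.

We do this for \emph{Eisenstein data} $(\sigb,\Theta,S)$, see Definition \ref{datum}. Here $\sigb$ is an $n$-dimensional representation in sufficiently general position, $\Theta$ is a set of real places of $F^+$ that records its weights, and $S$ is a set of bad places. Put
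\begin{equation}\label{chi}
\chi^+=n^2(f-|\Theta|)-\tfrac12fn(n-1),\qquad \chi^-=n^2|\Theta|-\tfrac12fn(n-1).
\end{equation}
These are Euler characteristics of Selmer groups, and $\chi^++\chi^-=nf$.

\begin{mainThm}\label{boundary}
Let $(\sigb,\Theta,S)$ be an Eisenstein datum with $\chi^+,\chi^-\ge2$, and let $D$ be admissible and split outside $S$. Suppose that $\sigb\oplus\sigb^{c,\vee}\epsilon^{1-2n}$ is attached to a maximal ideal in the support of $H^d(Y_\KK,\ZZ_p)$, where $\KK$ is neat and is hyperspecial at $p$ and outside $S$. Then $\sigb$ is automorphic for $D^\times$ of weight $n\Theta$, in the sense of Section \ref{weights}.
\end{mainThm}

Here is the idea. If the boundary contributed nothing, the cohomology would be concentrated in the middle degree, and patching would turn it into a maximal Cohen--Macaulay module. The Galois action cuts out $nf+1$ summands of this module. Away from the reducible locus they are successive twists of one sheaf by a line bundle. At a generic point of the reducible locus the geometry resembles the cone over $\mathbb{P}^{\chi^+-1}\times\mathbb{P}^{\chi^--1}$, on which at most $nf-1$ successive twists can be Cohen--Macaulay.

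\begin{Rem}
The Cohen--Macaulay range for modules of covariants is due to Stanley \cite{Stanley} and Van den Bergh \cite{VdB}. That such modules should appear in the cohomology is part of the conjectures of Emerton and Zhu, see \cite{Zhu}. The use of the centre and of twists to shift cohomological degrees comes from \cite{ACC}. For Taylor--Wiles primes in the residually reducible case see \cite{SW,DT}. We choose some of ours so as to control cup products by means of commutators, a device familiar from the theory of governing fields \cite{Smith}.
\end{Rem}

\subsection{Overview of the paper}
Section \ref{aut} concerns automorphic forms on $U_D$, and Section \ref{coh} describes the cohomology of $Y_\KK$ and of its boundary. In Section \ref{sel} we study the reducible locus and construct the auxiliary primes. Section \ref{act} analyses the Galois action on the middle cohomology. The core of the argument is Section \ref{core}, which proves Theorem \ref{boundary}. Theorem \ref{JL} is deduced in Section \ref{proofs}.

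We fix $\overline{\QQ}_p\cong\mathbb{C}$ and write $\Sigma$ for the set of embeddings of $F^+$. A subset of $\Sigma$ is identified with its indicator function. The ring $\OO$ is the ring of integers of a finite extension of $\QQ_p$, enlarged when necessary, with uniformiser $\varpi$ and residue field $\FF$. Normalisations are those of \cite{ACC}, so the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. For a representation $\sigma$ of $G_F$ we put $\sigma'=\sigma^{c,\vee}\epsilon^{1-2n}$.

\section{Automorphic forms}\label{aut}
\subsection{Unitary groups}
Choose a positive involution $*$ of the second kind on $D$. Let $U_D/F^+$ be the unitary group of the hyperbolic skew-Hermitian plane over $D$. It is an inner form of the quasi-split group $U_{2n}$, and the two are locally isomorphic except below the places where $D$ ramifies. At a split place $vv^c$ it is $\GL_2(D_v)$.

The Siegel parabolic $P$ has Levi subgroup $D^\times$ and abelian unipotent radical. Let $\uu$ be the $p$-adic Lie algebra of this radical, with scalars extended to $\OO$. We identify the Levi subgroup with $D^\times$ so that $\uu^\vee=\bigoplus_{\tau\in\Sigma}\uu_\tau^\vee$, where $\uu^\vee_\tau$ is the tensor product of the standard representations at the two embeddings above $\tau$.

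Choose an extension of each $\tau\in\Sigma$ to $F$. The homomorphism $z\mapsto\operatorname{diag}((z/\bar z)1_n,1_n)$ at each real place defines a Shimura datum of abelian type for $\operatorname{Res}_{F^+/\QQ}U_D$. Its Shimura varieties $Y_\KK$ are defined over $\Ft$, and their complex points are the locally symmetric spaces of $U_D$.

\subsection{Transfer}
Let $\pi$ be a discrete automorphic representation of $U_D$. By \cite[\S3.3]{KMSW} and \cite{Shin} it has a \emph{parameter} $\boxplus_i\Pi_i[m_i]$, where the $\Pi_i$ are conjugate self-dual cuspidal representations of general linear groups over $F$. The parameter matches the infinitesimal character of $\pi$. It also matches the Satake parameters above every odd prime at which $F$, $D$ and $\pi$ are unramified.

\begin{Prop}\label{transfer}
Let $\Pi$ be a cuspidal representation of $\GL_{2n}(\mathbb{A}_F)$, cohomological of weight $0$, which is a parameter for $U_{2n}$.
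\begin{enumerate}
\item Let $\pi$ be a discrete representation of $U_D$ with parameter $\Pi$. Then $\Pi$ is unramified wherever $\pi$ is, and $\pi_v\cong\Pi_v$ at the split places where $D$ is split.
\item Suppose that, at each place where $D$ ramifies, $\Pi_v$ is induced from two discrete series representations of $\GL_n(F_v)$. Then $\Pi$ is the parameter of a cuspidal representation contributing to $H^d(Y_\KK,\mathbb{C})$ for some $\KK$. One may take $\KK$ hyperspecial wherever $U_D$ and $\Pi$ are unramified.
\end{enumerate}
\end{Prop}
\begin{proof}
Take the part of the stabilised discrete trace formula for $U_D$ \cite{Arthur} that belongs to the Satake parameters and infinitesimal character of $\Pi$. Representations of proper Levi subgroups transfer to non-cuspidal isobaric sums, by \cite{BR} and the existence of parameters. So they do not contribute. By the stable multiplicity formula \cite[Theorem 5.1.2]{Mok} the proper endoscopic groups do not contribute either, and
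\[
\sum_\pi m(\pi)\operatorname{tr}\pi(\phi)=\prod_v\phi_v^*(\Pi_v).
\]
Here $\pi$ runs over the representations with parameter $\Pi$, and $\phi_v^*(\Pi_v)$ is the stable character of the packet of $\Pi_v$ evaluated on the transfer of $\phi_v$ to $U_{2n}$.

Where $U_D$ is quasi-split, the local factor is the sum of the characters in the packet. Linear independence of characters gives (1). In case (2), each remaining factor is up to sign the character of a nonzero representation of $\GL_2(D_v)$, by \cite{DKV}. So some $\pi$ occurs that is spherical at the required places and is a discrete series with trivial infinitesimal character at infinity. Being discrete and tempered at infinity, it is cuspidal. It has cohomology in degree $d$.
\end{proof}

\subsection{Galois representations}
We use the following, for which see \cite[Theorem 2.1.1]{BLGGT}. The statement about the sign is due to Bella\"iche and Chenevier \cite{BCsign}.

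\begin{Thm}\label{rPi}
For $\Pi$ as above there is a semisimple representation $r_\Pi:G_F\to\GL_{2n}(\overline{\QQ}_p)$ with Hodge--Tate weights $0,\dots,2n-1$ at each embedding. It is compatible with the local Langlands correspondence at all finite places, including monodromy, and is crystalline above $p$ if $\Pi$ is unramified there. It carries a perfect symmetric pairing with
$\langle r_\Pi(g)x,r_\Pi(cgc)y\rangle=\epsilon^{1-2n}(g)\langle x,y\rangle$.
\end{Thm}

The same reference, applied to twists of the $\Pi_i$, attaches a Galois representation to every discrete cohomological $\pi$. It is a sum of $\sum m_i$ representations, each conjugate self-dual up to twist.

\section{Cohomology of unitary Shimura varieties}\label{coh}
\subsection{The boundary}\label{bdry}
The letter $S$ denotes a finite $c$-stable set of places of $F$. It always contains the places dividing $2p\operatorname{disc}(F)$ and those where $D$ ramifies. A place of $F$ is \emph{good} if it is split over $F^+$ and no place of the same residue characteristic lies in $S$ or divides the level. Our Hecke algebras are generated by the operators at good places. A Galois representation is \emph{attached} to a system of eigenvalues if its Frobenius polynomials at good places are the Hecke polynomials of \cite[\S2.2]{ACC}. On Galois representations, the Satake transform from $U_D$ to $D^\times$ is $\sigma\mapsto\sigma\oplus\sigma'$.

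We recall three facts about Borel--Serre boundaries; see \cite[\S\S3--4]{NT}, \cite[\S5.2]{Scholze} and \cite[\S2.4]{ACC}.
\begin{enumerate}[label=(B\arabic*)]
\item The boundary is stratified by rational parabolic subgroups. A system of eigenvalues in the ordinary or compactly supported cohomology of a stratum is the Satake transform of a system for its Levi subgroup, with some finite coefficients.
\item The interior cohomology of $X^D_K$ is a Hecke-equivariant subquotient of $H^\bullet(\partial Y_\KK)$ for suitable $\KK$.
\item Let $\KK$ be neat and hyperspecial at $p$. The Siegel stratum $Y^P_\KK$ is a disjoint union of torus bundles over spaces $X^D_K$ with $K$ maximal at $p$. The Leray spectral sequence of each bundle is Hecke-equivariant, with terms $H^i(X_K^D,\bigwedge^j\uu^\vee)$.
\end{enumerate}
If the intersection of $\KK$ with $P$ is the semidirect product of $K$ and a unipotent group, then the spectral sequence of the corresponding bundle degenerates. Indeed, multiplication by an integer $t$ on the fibres acts on $\bigwedge^j\uu^\vee$ by $t^j$. For a primitive root $t$ these scalars are distinct modulo $p$, since $0\le j\le d<p-1$.

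The next result extends Scholze's construction in a routine way. It holds for algebras of any degree with an involution of the second kind.

\begin{Prop}\label{galois}
Every system of eigenvalues in the ordinary or compactly supported cohomology of $Y_\KK$ or $X^D_K$, with coefficients in a finite-dimensional mod $p$ representation of the level at $p$, has a semisimple Galois representation attached to it.
\end{Prop}
\begin{proof}
Shrinking the level, we may assume that the coefficients are trivial. Poincar\'e duality passes between the two kinds of cohomology. By \cite[Theorem 4.3.1]{Scholze}, a system in $H_c^\bullet(Y_\KK,\Fbar)$ is the reduction of that of a holomorphic cusp form of large weight. This settles the case of $Y_\KK$.

For $X^D_K$ we use induction on the degree. By (B1) we may assume that the system is interior. Let $E_v$ be the multiset of roots of its Hecke polynomial at $v$. These all lie in one finite field $\FF_1$. Let $\ell>2f$ be a prime not dividing $p|\FF_1^\times|$. Let $\lambda$ be a Dirichlet character of order $\ell$ and large prime conductor, viewed on $G_F$. By (B2), applied to the system and to its twist, there are semisimple representations $r_1$ and $r_\lambda$ with Frobenius eigenvalues $E_v\sqcup E_v'$ and $\lambda(v)E_v\sqcup\lambda(v)^{-1}E'_v$, where $E_v'\subset\FF_1$.

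These representations agree on $\ker\lambda$. Also $r_1(\ker\lambda)=r_1(G_F)$, because $\lambda$ is totally ramified at a place where $r_1$ is unramified. So if $r_1=\bigoplus\sigma_i$ with $\sigma_i$ irreducible, Clifford theory gives $r_\lambda=\bigoplus\sigma_i\lambda^{a_i}$. Comparing the $\ell$-parts of the eigenvalues shows that $a_i=\pm1$, and that $\bigoplus_{a_i=1}\sigma_i$ has eigenvalues $E_v$ whenever $\lambda(v)\ne1$. By Chebotarev's theorem this representation is independent of $\lambda$, and every good $v$ has $\lambda(v)\neq1$ for some $\lambda$.
\end{proof}

\subsection{Weights and twists}\label{weights}
For $m\in\ZZ^\Sigma$ let $\xi_m=\prod_\tau(\tau\circ N_{F/F^+}\circ\Nrd)^{m_\tau}$, a character of $K_p$. For $\Theta\subset\Sigma$ we have $\bigotimes_{\tau\in\Theta}\bigwedge^{n^2}\uu_\tau^\vee=\xi_{n\Theta}$. We say that $\rhob$ is automorphic for $D^\times$ \emph{of weight $m$} if it arises from $H^\bullet(X^D_K,\Fbar(\xi_m))$ with $K$ neat and maximal at $p$.

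A mod $p$ character of $G_F$ has \emph{type $m$} if, on the inertia groups above $p$, it is the reduction of crystalline characters with Hodge--Tate weight $m_\tau$ at both embeddings above $\tau$. Since $n^2<p-1$, Hodge--Tate weights that lie in a given interval of length $n^2$ are determined by this reduction. We shall use three elementary facts.
\begin{enumerate}[label=(T\arabic*)]
\item If $\rhob$ is automorphic of weight $m$ and $\psi$ has type $m'$, then $\rhob\psi$ is automorphic of weight $m+m'$. This follows by multiplying by $\psi\circ\Nrd$.
\item If $\sigb$ is automorphic of weight $m$, then $\sigb'$ is automorphic of weight $n\Sigma-m$. This follows by applying $g\mapsto(g^*)^{-1}$ and twisting by $\epsilon^{-n}$.
\item If $\rhob$ occurs with coefficients $\bigotimes_\tau\bigwedge^{i_\tau}\uu^\vee_\tau$, then $\det\rhob$ has type $(\frac12n(n-1)+i_\tau)_\tau$. This follows from the action of the centre and class field theory.
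\end{enumerate}

\subsection{Eisenstein data}
Given $\sigb:G_F\to\GL_n(\FF)$, put
\[
\rb=\sigb\oplus\sigb',\qquad W^+=\Hom(\sigb',\sigb),\qquad W^-=\Hom(\sigb,\sigb').
\]

\begin{Def}\label{datum}
The triple $(\sigb,\Theta,S)$ is an Eisenstein datum if the following hold.
\begin{enumerate}[label=(E\arabic*)]
\item $\emptyset\ne\Theta\subsetneq\Sigma$, and $\det\sigb$ has type $\frac12n(n-1)\Sigma+n^2\Theta$.
\item $\sigb$ has large image, and the image of $G_{\Ft(\mu_{p^\infty})}$ under its $2f$ conjugates contains $(\FF_p^\times\SL_n(\FF_0))^{2f}$.
\item $\sigb$ is unramified outside $S$, and $H^\bullet(F_v,W^\pm)=0$ for all $v\in S$ not dividing $p$.
\item There is a prime $q_0$, completely split in $F$ and not below $S$, such that for $v\mid q_0$ the eigenvalues $a_i$ of $\rb(\Frob_v)$ satisfy $a_i/a_j\ne q_0$ for $i\neq j$.
\end{enumerate}
\end{Def}

We fix such a datum until the end of Section \ref{core}, together with an admissible $D$ split outside $S$. Let $\mm$ be the maximal ideal of the Hecke algebra of $U_D$ defined by $\rb$.

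\begin{Lem}\label{siegel}
Let $\KK$ be neat and hyperspecial at $p$. Then $H^\bullet(\partial Y_\KK,\OO)_\mm=H^\bullet(Y^P_\KK,\OO)_\mm$, and this group is finite. If it is nonzero, then $\sigb$ is automorphic for $D^\times$ of weight $n\Theta$.
\end{Lem}
\begin{proof}
By (B1) and Proposition \ref{galois}, any other stratum gives representations with at least three constituents. This proves the equality.

Suppose that $\bigotimes_\tau\bigwedge^{i_\tau}\uu_\tau^\vee$ contributes in (B3). The corresponding representation for $D^\times$ is $\sigb$ or $\sigb'$. By (T3) and (E1), the vector $(i_\tau)$ is $n^2\Theta$ in the first case and $n^2(\Sigma\setminus\Theta)$ in the second. So the coefficients are $\xi_{n\Theta}$ or $\xi_{n(\Sigma\setminus\Theta)}$, and (T2) gives the last assertion. By Dirichlet's unit theorem both characters have infinite order on $\OO_F^\times$. A subgroup of finite index in $\OO_F^\times$ is central in the arithmetic groups, so the cohomology is torsion.
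\end{proof}

\subsection{Vanishing theorems}
The following is the case of \cite[Theorem 1.5]{YZ} that we need. That theorem applies to Shimura varieties of abelian type when $p$ exceeds the Coxeter number, and its genericity hypothesis is (E4). For the quasi-split group the result goes back to Caraiani and Scholze \cite{CS}.

\begin{Thm}\label{vanishing}
If $\KK$ is neat and hyperspecial at $q_0$, then $H^i(Y_\KK,\FF)_\mm=0$ for $i<d$ and $H^i_c(Y_\KK,\FF)_\mm=0$ for $i>d$.
\end{Thm}

A \emph{Taylor--Wiles set} is a finite set $Q$ of places $q=\tilde q\tilde q^c$ of $F^+$, split in $F$ and away from $S$ and $q_0$, such that $Nq\equiv1\bmod p$ and $\rb(\Frob_{\tilde q})$ has distinct eigenvalues. Then $H^\bullet(F_{\tilde q},W^\pm)=0$. Let $\KK$ be neat, and hyperspecial at $p$ and outside $S\cup Q$. Put $H=H^d(Y_\KK,\OO)_\mm$ and let $\TT$ be the image of the Hecke algebra in $\End(H)$. If $H\ne0$ we call $\TT$ a \emph{Hecke algebra of level $Q$}.

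\begin{Prop}\label{hecke}
The module $H$ is torsion-free and surjects onto $H^d(\partial Y_\KK,\OO)_\mm$. Suppose that $H\neq0$.
\begin{enumerate}
\item The ring $\TT$ is reduced. Each of its $\overline{\QQ}_p$-points has a cuspidal parameter $\Pi$, unramified above $p$ and outside $S\cup Q$, and $r_\Pi$ is irreducible.
\item The representation $\sigb$ is Fontaine--Laffaille above $p$. Its weights are $n,\dots,2n-1$ at the embeddings above $\Theta$ and $0,\dots,n-1$ at the others.
\end{enumerate}
\end{Prop}
\begin{proof}
The first sentence follows from Theorem \ref{vanishing}. By Lemma \ref{siegel}, $H[1/p]$ is interior cohomology, so it is semisimple and comes from the discrete spectrum. If a parameter were not cuspidal, $\sigb$ would be conjugate self-dual up to twist, contrary to (E2). Proposition \ref{transfer} gives the assertion on ramification.

Thus $r_\Pi$ is crystalline, and at each embedding the weights of $\sigb$ form an $n$-element subset of $\{0,\dots,2n-1\}$. By (E1) their sum is maximal above $\Theta$ and minimal elsewhere. This proves (2).

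If $r_\Pi$ were reducible, it would have a constituent lifting $\sigb$. Its determinant would come from an algebraic Hecke character. The sum of its weights at the two embeddings above $\tau$ would then be independent of $\tau$. This contradicts (2), because $\emptyset\ne\Theta\ne\Sigma$.
\end{proof}

\section{The reducible locus}\label{sel}
\subsection{Matrix coefficients}\label{gma}
Let $\TT$ be a Hecke algebra of level $Q$. By \cite[Theorem 1.4.4]{BC}, the $r_\Pi$ are given by a representation $r$ over $\TT[1/p]$, and
\[
r=\begin{pmatrix}\alpha&\beta^+\\ \beta^-&\alpha'\end{pmatrix},\qquad
\cA:=\TT[r(G_F)]=\begin{pmatrix}M_n(\TT)&M_n(B^+)\\ M_n(B^-)&M_n(\TT)\end{pmatrix}.
\]
Here $B^\pm\subset\TT[1/p]$ are finitely generated $\TT$-modules and $J=B^+B^-$ is a proper ideal of $\TT$. The modules $B^\pm$ are faithful, since every $r_\Pi$ is irreducible.

The pairing of Theorem \ref{rPi} defines an involution $r(g)^\dagger=\epsilon^{1-2n}(g)r(cgc)^{-1}$ of $\cA$, which exchanges the two residual blocks. Lift $\operatorname{diag}(1_n,-1_n)$ to an element $u$ with $u^\dagger=-u$, and use its two spectral idempotents to define the blocks. The two subspaces are then isotropic, and we take dual bases in them. In these bases $\dagger$ transposes each block and exchanges the two diagonal blocks.

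Let $R_Q$ be the universal ring for deformations of $\sigb$ that are Fontaine--Laffaille above $p$ and unramified outside $S\cup Q$. The representation $\sigma=\alpha\bmod J$ is a quotient of the stable lattice $\TT^n\oplus(B^-)^n$, so it is Fontaine--Laffaille. Since $\alpha'\equiv\sigma'\bmod J$, it defines a surjection $R_Q\to\TT/J$.

Extend $W_\sigma^+=\Hom(\sigma',\sigma)$ and $W^-_\sigma=\Hom(\sigma,\sigma')$ to $G_{F^+}$ by letting $c$ act as $w\mapsto-w^t$. Let $L$ be a finite quotient of $B^+/JB^+$. Then $x=\beta^+\alpha'^{-1}$ is a cocycle with values in $W_\sigma^+\otimes L$, and the formula for $\dagger$ gives $x(cgc)=-x(g)^t$. So $x$ extends to $G_{F^+}$. Doing the same for $B^-$, we obtain classes
\begin{equation}\label{class}
x_L\in H^1(G_{F^+,S\cup Q},W^\pm_\sigma\otimes L).
\end{equation}
The corresponding extensions are quotients of stable lattices in $r$, hence Fontaine--Laffaille above $p$. For $L=\FF$ the class is nonzero, by \cite[Theorem 1.5.5]{BC}.

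\subsection{Selmer groups}
Let $H^1_f(W^\pm)\subset H^1(G_{F^+,S},W^\pm)$ consist of the classes that are Fontaine--Laffaille above $p$, and let $h^\pm$ be its dimension. Allowing ramification at a Taylor--Wiles set does not change this group. Let $H^1_f(W^\mp(1))$ be the dual Selmer group. In the rest of this section we assume that some Hecke algebra is nonzero, so that Proposition \ref{hecke}(2) holds.

\begin{Lem}
The dual Selmer group of $H^1_f(W^\pm)$ has dimension $h^\pm-\chi^\pm$.
\end{Lem}
\begin{proof}
We apply the Greenberg--Wiles formula \cite[\S2.3]{DDT}. The global invariants vanish by (E2), and the places of $S$ not dividing $p$ contribute nothing by (E3).

By \cite[\S2.4.1]{CHT}, an embedding $\tau$ contributes to $W^+$ the number of pairs consisting of a weight of $\sigb$ and a larger weight of $\sigb'$. This is $n^2$ for $\tau\notin\Theta$ and $0$ otherwise. For $W^-$ the two cases are exchanged.

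A complex conjugation has the form $gc$, with $g\,cgc=1$ and $\epsilon(g)=1$. Put $a=\sigb(g)$, so that $\sigb'(g)=a^t$. Then $gc$ fixes $w\in W^+$ exactly when $wa^t$ is alternating. So each real place contributes $-\frac12n(n-1)$, and the same holds for the dual module $W^-$.
\end{proof}

\subsection{Auxiliary primes}
\begin{Lem}\label{scalar}
If $\rhob$ has large image, there is $g_0\in G_{\Ft}$ with $\overline\epsilon(g_0)\ne1$ on which all conjugates of $\rhob$ are scalar.
\end{Lem}
\begin{proof}
Take $g\in G_{\Ft}$ such that $\overline\epsilon(g)$ generates $\FF_p^\times$. Each conjugate sends $g^n$ into $\Fbar^\times\SL_n(\FF_0)$. Now multiply $g^n$ by a suitable element of the commutator subgroup.
\end{proof}

The next proposition says that, for a good choice of $Q$, the relations in $B^\pm$ are given by generic matrices.

\begin{Prop}\label{primes}
There is an integer $s$ with the following property. For every $e\ge1$ there are a Taylor--Wiles set $Q=Q_0\sqcup Q_1$ of size $s$, with $Nq\equiv1\bmod p^e$ for $q\in Q$, and a homomorphism
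\[
\eta=(\eta_q):G_F\to\Omega:=(\ZZ/p^e)^{Q_1},
\]
such that:
\begin{enumerate}
\item $\eta_q$ is totally ramified at $\tilde q$, unramified elsewhere, and trivial on the decomposition groups at $S$.
\item The map $H^1(G_{F,S},\ad\sigb(1))\to\bigoplus_{q\in Q}H^1(F_{\tilde q},\ad\sigb(1))$ is injective.
\item Let $R_Q\to\FF[\Omega]$ classify the twist of $\sigb$ by $\eta$, and let $I\subset\FF[\Omega]$ be the augmentation ideal. For every Hecke algebra of level $Q$ there are generators $b^\pm=(b^\pm_j)_{j\le h^\pm}$ of $B^\pm$, and matrices $\Phi^\pm$ of size $(h^\pm-\chi^\pm)\times h^\pm$ over the maximal ideal of $R_Q$, with
\[
\Phi^\pm b^\pm=0\quad\text{in }B^\pm/JB^\pm.
\]
The entries of $\Phi^+$ and $\Phi^-$ together map to a basis of $I/I^2$.
\end{enumerate}
\end{Prop}
\begin{proof}
Let $G_1=\ker\rb\cap G_{F(\mu_{p^\infty})}$. By (E2) there is $\gamma\in G_{F(\mu_{p^\infty})}$ such that $\rb(\gamma)$ is diagonal with distinct entries. We take it to have pro-order prime to $p$. There is also $g_1\in G_{F(\mu_{p^\infty})}$ with $\rb(g_1)=\operatorname{diag}(a1_n,1_n)$, where $a$ generates $\FF_p^\times$. Both $g_1$ and the element $g_0$ of Lemma \ref{scalar} are central in $G_F/G_1$.

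These two elements show that the four absolutely irreducible modules $W^\pm$, $W^\pm(1)$ are pairwise non-isomorphic. On each of them, and on $\ad\sigb(1)$, one of the two elements acts by a scalar different from $1$. Hence restriction of $H^1$ to $G_1$ is injective for all five modules.

\emph{Step 1: the set $Q_0$.} Represent a nonzero class in $H^1(G_{F,S},\ad\sigb(1))$ by a cocycle $y$ with $y(\gamma)=0$. The span of $y(G_1)$ is a nonzero submodule, so it contains the scalars or the trace zero matrices. Thus $y(g)\notin(\gamma-1)\ad\sigb$ for some $g\in G_1$. The class is then nonzero at any place whose Frobenius is close to $g\gamma$. Finitely many such $g$, chosen independently of $e$, detect all classes. Chebotarev's theorem gives a set $Q_0$ satisfying (2). We choose its places after the set $S'$ below and disjoint from it.

\emph{Step 2: cochains.} Choose cocycles $x_j^\pm$ and $y_i^\pm$ representing bases of $H^1_f(W^\pm)$ and of its dual Selmer group, all vanishing on the group generated by $\gamma$. The class $x^\pm_j\cup y^\pm_i\in H^2(F^+,\FF(1))$ is locally trivial everywhere, hence trivial. So $x^\pm_j\cup y^\pm_i=d\varphi^\pm_{ij}$ for a continuous cochain $\varphi^\pm_{ij}$. All these cochains factor through $G_{F^+,S'}$ for a finite set $S'\supset S$. They vanish on $\gamma$, because they are homomorphisms on the group it generates.

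For $g,h\in G_1$ we have, dropping superscripts,
\[
\varphi_{ij}([g,h])=\langle x_j(h),y_i(g)\rangle-\langle x_j(g),y_i(h)\rangle .
\]
The tuple of all the $x_j^\pm$ and $y_i^\pm$ is an equivariant homomorphism from $G_1$ to a direct sum of copies of the four modules. Its image spans this sum over $\FF$. Indeed, the modules are absolutely irreducible and distinct, and the restricted classes with values in each are linearly independent. By bilinearity, the vectors $(\varphi^\pm_{ij}([g,h]))_{\pm,i,j}$ span the space of all pairs of matrices. Choose commutators $\kappa$ whose vectors form a basis.

\emph{Step 3: the set $Q_1$.} For each such $\kappa$ choose a new place $\tilde q\notin S'$ of degree one with Frobenius close to $\gamma\kappa$, and write $\kappa=\kappa_q$. The $x_j^\pm$ and $y_i^\pm$ vanish on its decomposition group. On that group $\varphi_{ij}^\pm$ is an unramified homomorphism with value $\varphi^\pm_{ij}(\kappa_q)$ on Frobenius.

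A class in the finite group $H^1(G_{F,S'},\mu_{p^e})$ restricts to a homomorphism on $G_{F(\mu_{p^\infty})}$, which kills $\gamma\kappa_q$. So we may assume that all these classes are trivial at $\tilde q$. This means that an element of $F^\times$ whose valuations outside $S'$ are divisible by $p^e$ is a $p^e$-th power at $\tilde q$. Class field theory now gives $\eta_q$ as in (1), trivial on the decomposition groups at all of $S'$.

\emph{Step 4: the relations.} We treat $B^+$; the other case differs by a sign. Let $\varepsilon_q$ be the standard basis of $I/I^2$. The map $R_Q\to\FF[\Omega]/I^2$ is surjective, as one sees from the determinant. Put $L=(B^+/JB^+)\otimes_{R_Q}\FF[\Omega]/I^2$. The action on $W_\sigma^+\otimes L$ is that on $W^+\otimes_\FF L$ twisted by $1+\sum_q\eta^+_q\varepsilon_q$. Here $\eta_q^+$ is the corestriction to $F^+$ of $\eta_q\bmod p$.

The class \eqref{class} has a representative $\sum_jx_j\otimes b_j+x'$, where $b_j\in B^+$ and the cochain $x'$ takes values in $W^+\otimes IL$. The $b_j$ generate $B^+$, since otherwise some quotient $\FF$ of $B^+$ would give the zero class. The cocycle condition reads
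\[
dx'=-\sum_{q,j}(\eta_q^+\cup x_j)\otimes\varepsilon_qb_j .
\]
Therefore, for each $i$, the cochain
\[
x'\cup y_i-\sum_{q,j}(\eta^+_q\cup\varphi_{ij})\otimes\varepsilon_qb_j
\]
is a $2$-cocycle with values in $IL(1)$. We compute its local invariants.

Outside $S'\cup Q_1$ everything is unramified, so the invariant vanishes. At $Q_0$ this uses the vanishing of the local cohomology of $W^+$. At a place of $S'$ the $\eta_q^+$ vanish. There $x'$ is a local cocycle satisfying the Selmer condition, so it is orthogonal to $y_i$. At $q\in Q_1$ the cocycle $y_i$ vanishes and only $\eta_q^+$ is ramified. The invariant is thus $u_q\sum_j\varphi_{ij}(\kappa_q)\varepsilon_qb_j$, where $u_q\ne0$ depends only on $q$. The invariants sum to zero, and so
\[
\sum_j\Big(\sum_{q\in Q_1}u_q\varphi_{ij}(\kappa_q)\varepsilon_q\Big)b_j=0\quad\text{in }L .
\]
By Step 2 the coefficients in brackets, taken for both signs, form a basis of $I/I^2$. Since the $b_j$ generate, these relations lift to relations over $R_Q$ in $B^+/JB^+$.
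\end{proof}

\section{The Galois action on the middle cohomology}\label{act}
Let $\TT$ be a Hecke algebra of level $Q$, acting on $H$. This section proves the following.

\begin{Prop}\label{chain}
There are $\TT$-lattices $M_0,\dots,M_{nf}$ in a faithful $\TT[1/p]$-module $M$ such that $B^+M_k\subset M_{k+1}$ and $B^-M_{k+1}\subset M_k$. Each $M_k$ is isomorphic to a direct summand of $H$. Every endomorphism of the $\TT[G_{\Ft}]$-module $H$ acts on $M$, compatibly with these isomorphisms and decompositions.
\end{Prop}

\subsection{The congruence relation}
For $\tau\in\Sigma$ let $r^\tau$ be the representation of $G_{\Ft}$ obtained from $r$ through the chosen embedding of $F$ above $\tau$. The congruence relation says that Frobenius at a completely split prime of hyperspecial level, acting on $H_c^d$, is a root of the Hecke polynomial attached to the Hodge cocharacter. It is proved for data of Hodge type in \cite{DHKZ}; see also \cite{Wedhorn}. It applies here because the product of our datum with a toric one is of Hodge type, as in \cite[\S3]{RSZ}. One takes the summand given by constant functions on the toric factor.

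By Chebotarev's theorem, each $g\in G_{\Ft}$ acting on $H$ is therefore annihilated by the characteristic polynomial of $g$ on
\begin{equation}\label{V}
V=\theta\otimes\bigotimes_{\tau\in\Sigma}\textstyle\bigwedge^nr^\tau .
\end{equation}
Here $\theta:G_{\Ft}\to\TT^\times$ is a character whose precise form will not matter.

\subsection{The image of Galois}
We make two observations. First, let $G'\subset G_{\Ft}$ be an open normal subgroup of index prime to $p$. Then
\begin{equation}\label{span}
\TT[r^\tau(G')]=\cA .
\end{equation}
Indeed, the residual image of $G'$ still contains $\SL_n(\FF_0)^2$, so the left side contains a lift of $M_n\times M_n$. After conjugating in $\cA^\times$, it is given by submodules of $B^+$ and $B^-$. If one of these were proper, a nonzero class \eqref{class} with $L=\FF$ would vanish on a subgroup of index prime to $p$. This is impossible. We have used that $p>2f$ does not divide $[\Ft:\QQ]$.

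Second, let $\mathcal{T}$ be the group of diagonal $2n\times2n$ matrices whose entries are $n$-th powers in $\FF_p^\times$. By (E2), the residual image of $\prod_\tau r^\tau$ contains $\mathcal{T}^\Sigma$. The kernel of reduction on $\cA^\times$ is pro-$p$. By the Schur--Zassenhaus theorem we may conjugate each $r^\tau$ in $\cA^\times$ so that the image contains the Teichm\"uller lift of $\mathcal{T}^\Sigma$. This group acts by distinct characters on the standard basis vectors of $\bigotimes_\tau\bigwedge^nr^\tau$. It also acts by distinct nontrivial characters on the root spaces of $\mathfrak{gl}_{2n}^\Sigma$.

\begin{Lem}\label{zariski}
At each point $\Pi$ of $\TT[1/p]$, the Zariski closure of the image of $\prod_\tau r_\Pi^\tau$ contains $\SL_{2n}^\Sigma$.
\end{Lem}
\begin{proof}
By \eqref{span}, $r^\tau_\Pi$ is irreducible. Its Hodge--Tate weights are distinct, so by Sen's theorem its restriction to the identity component of its Zariski closure is multiplicity-free. The Galois group permutes the irreducible summands through a group of order prime to $p$, since $p>2n$. Applying \eqref{span} to the kernel shows that there is only one summand.

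The Lie algebra of the full Zariski closure is normalised by $\mathcal{T}^\Sigma$, so it is a sum of root spaces and diagonal matrices. For fixed $\tau$, the roots that occur define a transitive relation on $\{1,\dots,2n\}$. As the action on the $\tau$-th factor is irreducible, all roots occur.
\end{proof}

The next argument is a form of those in \cite{BLR,Nekovar}.

\begin{Lem}\label{typic}
We have $H[1/p]\cong V\otimes_{\TT[1/p]}M$, where $M=\Hom_{\TT[G_{\Ft}]}(V,H[1/p])$.
\end{Lem}
\begin{proof}
Work over $\overline{\QQ}_p$ at a point $\Pi$. Let $\mathcal{G}$ be the Zariski closure of the Galois image in $\GL(V)\times\GL(H_\Pi)$. The congruence relation holds on all of $\mathcal{G}$. By Lemma \ref{zariski}, the image of $\mathcal{G}$ in $\GL(V)$ is generated by scalars and by the image $\mathcal{S}$ of $\SL_{2n}^\Sigma$. The kernel $\mathcal{U}$ acts unipotently, so it is the unipotent radical. Choose a Levi subgroup.

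The congruence relation shows that the scalars in this subgroup act on $H_\Pi$ as they do on $V$, and that every weight of $\mathcal{S}$ on $H_\Pi$ is a weight of $V$. The weights of $V$ form one Weyl orbit. So $H_\Pi\cong V^m$ as a representation of the Levi subgroup.

Suppose that $\mathcal{U}\ne1$. The weights of $\operatorname{Lie}\mathcal{U}\subset\End(V^m)$ lie in the root lattice, so it contains a vector $x\ne0$ of weight zero. For a general element $t$ of the maximal torus, $t\exp(x)$ has distinct eigenvalues on $V$ but is not semisimple on $H_\Pi$. This contradicts the congruence relation.
\end{proof}

\subsection{Proof of Proposition \ref{chain}}
Let $\mathcal{E}\subset\End(V)$ be the image of $\TT[G_{\Ft}]$. It preserves the lattice $H\subset V\otimes M$. Because of $\mathcal{T}^\Sigma$, it contains the projector onto each standard basis vector.

Fix $\tau$, and let $\mathfrak{L}$ be the set of $x\in\cA$ whose action as a derivation of the $\tau$-th factor of \eqref{V} lies in $\mathcal{E}$. This is a Lie subalgebra over $\TT$. It is normalised by $r^\tau(G_{\Ft})$, and it contains the diagonal matrix units $E_{jj}$. Conjugation by $\mathcal{T}$ shows that if $x\in\mathfrak{L}$ then each $x_{ik}E_{ik}$ lies in $\mathfrak{L}$. Applying this to $gE_{jj}g^{-1}$ gives
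\[
g_{ij}(g^{-1})_{jk}E_{ik}\in\mathfrak{L}\qquad\text{for all }g\in r^\tau(G_{\Ft})\text{ and all }i,j,k.
\]
If $i\neq k$ lie in the same block, take $j=k$ and $g$ reducing to $1+E_{ik}$. We find that $E_{ik}\in\mathfrak{L}$, so $\mathfrak{L}$ contains both diagonal blocks.

Now let $i$ and $j$ lie in different blocks, and let $g$ be arbitrary. There is $k$ in the block of $j$ such that $(g^{-1})_{jk}$ is a unit, so $g_{ij}E_{ik}\in\mathfrak{L}$. Brackets with the diagonal blocks move this entry to any position in its block. By \eqref{span} we conclude that $\mathfrak{L}=\cA$.

Let $w_0=\bigotimes_\tau(e_{n+1}\wedge\dots\wedge e_{2n})$. Define basis vectors $w_1,\dots,w_{nf}$ by replacing, one at a time and in one factor at a time, a vector $e_{n+i}$ by $e_i$. Put
\[
M_k=\{m\in M: w_k\otimes m\in H\}.
\]
The projectors show that $w_k\otimes M_k$ is a direct summand of $H$. The operators $B^+E_{i,n+i}$ and $B^-E_{n+i,i}$ give the required inclusions. An endomorphism commuting with $\mathcal{E}$ acts through $M$ and commutes with the projectors.\qed

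\section{The boundary does not vanish}\label{core}
\subsection{Cohen--Macaulay modules}
\begin{Lem}\label{window}
Let $m^+,m^-\ge2$, and let $A$ be a Noetherian local ring of dimension $N=m^++m^--1$. Let $M_0,\dots,M_N$ be finitely generated $A$-modules, each zero or of depth $N$. Suppose given commuting linear maps
\[
b_i^+:M_k\to M_{k+1}\quad(i\le m^+),\qquad b^-_j:M_{k+1}\to M_k\quad(j\le m^-).
\]
Suppose that both composites of $b^+_i$ and $b^-_j$ are multiplication by an element $z_{ij}$ independent of $k$, and that the $z_{ij}$ generate an ideal $J$ primary to the maximal ideal. Then all the $M_k$ are zero.
\end{Lem}
\begin{proof}
Consider the Koszul complex of the $b_i^+$,
\[
0\to M_0\to M_1^{\oplus m^+}\to\dots\to M_{m^+-1}^{\oplus m^+}\to M_{m^+}\to0,
\]
placed in degrees $0,\dots,m^+$. At a non-maximal prime some $z_{ij}$ is a unit. Then $b_i^+$ is an isomorphism in every degree and the complex is exact. So its cohomology has finite length, and equals its local hypercohomology. By the depth hypothesis the latter vanishes in degrees less than $N$. As $m^+<N$, the complex is exact. In particular $M_{m^+}=\sum_ib^+_iM_{m^+-1}$.

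The Koszul complex of the $b_j^-$ runs from $M_N$ to $M_{m^+-1}$. In the same way it gives $M_{m^+-1}=\sum_jb_j^-M_{m^+}$. Hence $M_{m^+}=JM_{m^+}$, and $M_{m^+}=0$. The $M_k$ are locally isomorphic on the punctured spectrum, so they all have finite length. By the depth hypothesis they vanish.
\end{proof}

\subsection{Proof of Theorem \ref{boundary}}
Suppose that $\sigb$ is not automorphic for $D^\times$ of weight $n\Theta$. By Lemma \ref{siegel}, the boundary cohomology localised at $\mm$ vanishes at every neat level that is hyperspecial at $p$. By Theorem \ref{vanishing}, all the localised cohomology considered below is then concentrated in degree $d$, also with coefficients in $\FF$.

\emph{Step 1: finite level.} For each $e$ take $Q$ as in Proposition \ref{primes}. Let $\KK_0(Q)\subset\KK$ be Iwahori at $Q$. Let $\Delta_e$ be the maximal $p$-quotient of $\prod_{q\in Q}(k(q)^\times)^{2n}$, and let $\KK_1(Q)$ be the kernel of $\KK_0(Q)\to\Delta_e$. Write $H_e$ and $\TT_e$ for the objects of level $\KK_1(Q)$.

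The localised cohomology at this level is computed by a perfect complex over $\OO[\Delta_e]$. Its reduction modulo the maximal ideal computes the cohomology at level $\KK_0(Q)$, and so has cohomology in one degree. Therefore $H_e$ is free over $\OO[\Delta_e]$, and its rank is that of $H^d(Y_{\KK_0(Q)},\OO)_\mm$.

Every lift of $\rb$ is a sum of characters at $\tilde q$. By Theorem \ref{rPi} and Proposition \ref{transfer}(1), all representations that contribute are irreducible principal series at $Q$. This has two consequences. First, those with Iwahori-fixed vectors are unramified. So the rank of $H_e$ is $((2n)!)^s$ times that of $H^d(Y_\KK,\OO)_\mm$, which is positive and independent of $e$. Second, fix a generator of tame inertia at $\tilde q$. The elementary symmetric functions of the $2n$ corresponding diamond operators act through $\TT_e$, as the coefficients of the characteristic polynomial of this generator on $r$.

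Proposition \ref{chain} now gives nonzero $\TT_e$-modules $M_{k,e}$, free of bounded rank over $\OO[\Delta_e]$. The generators $b^\pm_j$ of Proposition \ref{primes} define maps between them. The ideal $J$ is generated by the elements $z_{ij}=b_i^+b_j^-$, and the $2\times2$ minors of $(z_{ij})$ vanish. We lift the images of $\Phi^\pm$ from $\TT_e/J$ to $\TT_e$ in such a way that $\Phi^\pm b^\pm=0$ exactly.

\emph{Step 2: a presentation of $R_Q$.} Let $R^{\rm loc}$ be the completed tensor product, over $v\in S$, of the lifting rings of $\sigb|_{G_{F_v}}$. We impose the Fontaine--Laffaille condition above $p$ and no condition elsewhere. By \cite[\S2.4.1]{CHT} and \cite[Theorem 2.5]{Shotton},
\[
\dim R^{\rm loc}=1+n^2|S|+fn(n-1).
\]
The deformation ring framed at $S$ is a power series ring over $R_Q$ in $t=n^2|S|-1$ variables. There are $2s$ places of $F$ above $Q$. So by Proposition \ref{primes}(2) and the usual count \cite[\S6.2]{ACC}, this framed ring is generated over $R^{\rm loc}$ by $2ns-n^2f$ elements.

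The twists by the $\eta_q$ are trivial at $S$, so they define tangent vectors relative to $R^{\rm loc}$. By Proposition \ref{primes}(3), the entries of $\Phi^\pm$ are linearly independent on these vectors. We may therefore include them among the generators. We obtain a fixed power series ring $\mathcal{P}$ over $R^{\rm loc}$ and surjections
\begin{equation}\label{pres}
\mathcal{P}\to(\TT_e/J)[[y_1,\dots,y_t]],\qquad\dim\mathcal{P}-t=(1+2ns)-(nf-1),
\end{equation}
under which two matrices of distinct variables map to $\Phi^+$ and $\Phi^-$. Since $J$ has $h^+h^-$ generators, the rings $\TT_e$ have bounded embedding dimension.

\emph{Step 3: patching.} Fix a non-principal ultrafilter on the set of $e$. Take the limit of all these data modulo each power of the maximal ideal of $\TT_e$, and then the inverse limit. We obtain a complete Noetherian local ring acting on modules $M_0,\dots,M_{nf}$. Let $A$ be its image in $\End(\bigoplus M_k)$. The maps $b^\pm_j$, the elements $z_{ij}$, the matrices $\Phi^\pm$ and all the identities above pass to the limit. So does \eqref{pres}, with $A/J$ in place of $\TT_e/J$.

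Let $S_\infty=\OO[[\ZZ_p^{2ns}]]$, and let $S_\infty'$ be the subring generated topologically by the symmetric functions of Step 1. It is a power series ring over which $S_\infty$ is finite free, and it acts through $\TT_e$. As the ranks are bounded, the filtrations of $M_{k,e}$ defined by the maximal ideals of $S_\infty$ and of $\TT_e$ are cofinal uniformly in $e$. Hence the $M_k$ are nonzero and finite free over $S_\infty$. It follows that they are maximal Cohen--Macaulay $A$-modules, and that $A$ is equidimensional of dimension $1+2ns$.

\emph{Step 4: the contradiction.} Let $\pp$ be a prime of $A$ minimal over $J$. Write the rank of $\Phi^\pm$ modulo $\pp$ as $h^\pm-\chi^\pm-\delta^\pm$, where $\delta^\pm\ge0$. For a matrix of variables of the same size, this bound on the rank defines a locus of codimension $\delta^\pm(\delta^\pm+\chi^\pm)$. So \eqref{pres} gives
\[
\dim A_\pp\ge nf-1+\delta^+(\delta^++\chi^+)+\delta^-(\delta^-+\chi^-).
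\]

On the other hand, over $A_\pp$ the relations $\Phi^\pm b^\pm=0$ express all the $b_j^\pm$ in terms of $\chi^\pm+\delta^\pm$ of them. Thus $JA_\pp$ is generated by the entries of a $(\chi^++\delta^+)\times(\chi^-+\delta^-)$ matrix whose $2\times2$ minors vanish. Its fibre cone is then a quotient of the coordinate ring of the matrices of rank at most one. The ideal $JA_\pp$ is primary to the maximal ideal, so its fibre cone has the same dimension as $A_\pp$. Hence
\[
\dim A_\pp\le nf-1+\delta^++\delta^- .
\]
The two inequalities force $\delta^+=\delta^-=0$ and $\dim A_\pp=\chi^++\chi^--1$.

Lemma \ref{window} now applies with $m^\pm=\chi^\pm$, both to $M_0,\dots,M_{nf-1}$ and to $M_1,\dots,M_{nf}$. It shows that every $M_k$ vanishes at $\pp$. This is absurd, since $A$ acts faithfully on their sum.\qed

\section{Proof of the main result}\label{proofs}
Both parts of Theorem \ref{JL} are contained in the following statement.

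\begin{Thm}\label{JL2}
Let $D_1$ and $D_2$ be admissible, and let $\rhob$ have large image and be automorphic for $D_1^\times$. Suppose that $\rhob|_{G_{F_v}}$ has only scalar endomorphisms wherever $D_2$ ramifies. Then $\rhob$ is automorphic for $D_2^\times$.
\end{Thm}

Let $\mathfrak{n}$ be the maximal ideal attached to $\rhob$, so that $H^\bullet(X_K^{D_1},\FF)_{\mathfrak n}\ne0$. By the Hochschild--Serre spectral sequence we may take $K$ to be a neat principal congruence subgroup of level prime to $p$. We write $X_K$ for $X_K^{D_1}$.

\subsection{Choice of a degree}
\begin{Lem}\label{centre}
There is a multiple $i$ of $n^2$ with $0<i<d$ such that $H^i(X_K,\OO(\nu\circ\Nrd))_{\mathfrak n}\ne0$ for every continuous character $\nu:\OO_{F,p}^\times\to1+\varpi\OO$.
\end{Lem}
\begin{proof}
Put $Z=F^\times\cap K\cong\ZZ^{f-1}$. Each component of $X_K$ is the classifying space of a group $\Gamma$, with $Z$ central in $\Gamma$ and $\Nrd(\Gamma)\subset Z$. Consider
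\[
\Gamma\to\Gamma/Z\times Z,\qquad\gamma\mapsto(\gamma,\Nrd\gamma).
\]
On the kernels of the projections to $\Gamma/Z$ this is the $n$-th power map of $Z$. As $p\nmid n$, it induces an isomorphism on cohomology with coefficients in $\FF$, and hence in $\OO(\nu)$. Thus
\[
R\Gamma(X_K,\OO(\nu\circ\Nrd))\cong C\otimes^{L}R\Gamma(Z,\OO(\nu)),\qquad C=\bigoplus_\Gamma R\Gamma(\Gamma/Z,\OO).
\]

A Hecke operator is a sum of composites of restrictions, conjugations and corestrictions between groups containing the same $Z$. Each composite acts through $C$, up to a value of $\nu$, which is $1$ modulo $\varpi$. Taking $\nu=1$, we find $j$ with $(H^j(C)/\varpi)_{\mathfrak n}\ne0$.

For any $\nu$, the complex $R\Gamma(Z,\OO(\nu))$ is a Koszul complex on $f-1$ elements of $\varpi\OO$. Its cohomology is nonzero in all degrees $1,\dots,f-1$. By the K\"unneth formula, the localised cohomology of $X_K$ is nonzero in degrees $j+1,\dots,j+f-1$. Since $f-1\ge n^2$, one of these is a multiple of $n^2$. It is at most $\dim X_K=d-1$.
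\end{proof}

Fix such an $i$, and fix $\Theta\subset\Sigma$ with $n^2|\Theta|=d-i$.

\subsection{Choice of a twist}
\begin{Lem}\label{twist}
There are a character $\psi:G_F\to\Fbar^\times$ of type $n\Theta$ and a set $S$ such that $(\rhob\psi,\Theta,S)$ is an Eisenstein datum. We may take $S$ to contain the places where $K$, $D_1$, $D_2$ or $\psi$ is ramified.
\end{Lem}
\begin{proof}
Let $S_0$ consist of all places above the primes that divide $2p\operatorname{disc}(F)$ or at which $K$, $D_1$, $D_2$ or $\rhob$ is ramified. By Lemma \ref{scalar} there is a prime $q_0\not\equiv1\bmod p$, completely split in $\Ft$ and not below $S_0$, such that $\rhob(\Frob_v)$ is scalar for all $v\mid q_0$. Choose a place $v_1$ of degree one and of new residue characteristic, with $Nv_1\equiv1\bmod(p-1)$.

We prescribe the following local characters. Above $p$ we take characters of type $n\Theta$. At the other places of $S_0$, and above $q_0$, we take the unramified character whose value on Frobenius is a fixed root of unity of large prime order. At $v_1$ we take a character that maps inertia onto $\FF_p^\times$.

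By Chevalley's theorem \cite{Chevalley} there is a finite set $T$ of further places with the following property. The product of our local characters is trivial on every element of $F^\times$ that is a unit away from the prescribed places and is congruent to $1$ at $T$. The places of $T$ are selected by Chebotarev conditions, so we may take them of degree one and of new, distinct residue characteristics. Class field theory gives a character $\psi$ with the prescribed components and no further ramification outside $T$. Let $S$ be the union of $S_0$ with the places where $\psi$ or $\psi^c$ ramifies.

Condition (E1) follows from (T3). For (E2), the group $\SL_n(\FF_0)^{2f}$ is perfect, so it survives both twisting and passage to an abelian extension. The scalars in each factor are supplied by the inertia groups above the residue characteristic of $v_1$.

Twisting by $\psi$ multiplies $W^\pm$ by $(\psi\psi^c)^{\pm1}$. If the root of unity has large enough order, then (E4) holds and $W^\pm$ and $W^\pm(1)$ have no local invariants at the places of $S_0$ not dividing $p$. They have none at $S\setminus S_0$ either, since there inertia acts by a nontrivial character. Local duality and the local Euler characteristic formula give (E3).
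\end{proof}

\subsection{From the boundary to a cusp form}
Put $\sigb=\rhob\psi$, and let $Y_\KK$ denote the Shimura varieties of $U_{D_1}$. The use of Fitting ideals below follows Mazur and Wiles \cite{MW}.

\begin{Prop}\label{up}
There is a Hecke algebra of level $\emptyset$ for $U_{D_1}$, and $\chi^+,\chi^-\ge2$.
\end{Prop}
\begin{proof}
Apply Lemma \ref{centre} to the quotient of $\xi_{n\Theta}$ by its Teichm\"uller part, and multiply by the Teichm\"uller lift of $\psi\circ\Nrd$. To do so we shrink $K$ at $S\setminus S_0$ to a subgroup $K'$ of index prime to $p$. We find that $\sigb$ occurs in the finite group $H^i(X_{K'},\OO(\xi_{n\Theta}))$.

Choose $\KK$ meeting $P$ in a semidirect product with Levi part $K'$. We have $i+n^2|\Theta|=d$. By Section \ref{bdry}, Lemma \ref{siegel} and Proposition \ref{hecke}, the localisation of this finite group is a subquotient of $H^d(Y_\KK,\OO)_\mm$. This proves the first assertion.

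Now apply Proposition \ref{primes} with $p^e>\max(h^+,h^-)$. Let $K''\subset K'$ be the kernel of $\eta\circ\Nrd$. The covering $X_{K''}\to X_{K'}$ has group $\Omega$, and the function $\eta\circ\Nrd$ trivialises it. So the cohomology of $X_{K''}$ is that of $X_{K'}$ tensored with $\OO[\Omega]$, with the Hecke action twisted by $\eta$. Repeating the argument at level $K''$ gives a Hecke algebra $\TT$ of level $Q$ and a homomorphism $\TT\to\FF[\Omega]$. It takes the trace of $r$ to that of $\sigb\eta\oplus(\sigb\eta)'$. By \cite[Proposition 1.5.1]{BC} it kills $J$ and induces the map $R_Q\to\FF[\Omega]$ of Proposition \ref{primes}.

Suppose that $\chi^+\le0$. Then $\Phi^+$ has a minor of size $h^+$, and this minor lies in the Fitting ideal of $B^+/JB^+$ over $\TT/J$. That ideal is zero, because $B^+$ is faithful over $\TT$ and Fitting ideals commute with base change. But the image of the minor in $I^{h^+}/I^{h^++1}$ is the determinant of a matrix of independent variables. It is nonzero since $h^+<p^e$. This contradiction shows that $\chi^+>0$. In the same way $\chi^->0$.

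By \eqref{chi}, the integers $\chi^\pm$ are divisible by $n$ if $n$ is odd and by $n/2$ if $n$ is even. For $n=2$ they are even, because $f$ is. So they are at least $2$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{JL2}]
Propositions \ref{up} and \ref{hecke} give a cuspidal parameter $\Pi$ of weight $0$, unramified above $p$ and outside $S$, with residual representation $\sigb\oplus\sigb'$. After a ramified extension of the coefficient field, $r_\Pi$ has a lattice whose reduction is this direct sum.

Let $v$ be a place where $D_2$ ramifies. Then $D_2$ also ramifies at $v^c$, so $\sigb$ and $\sigb'$ both have only scalar endomorphisms on $G_{F_v}$. By (E3), the restriction of $r_\Pi$ to $G_{F_v}$ is the direct sum of a lift of $\sigb$ and a lift of $\sigb'$. Each of these lifts has only scalar endomorphisms. Its Weil--Deligne representation is therefore indecomposable. It is also Frobenius-semisimple, since the unipotent part of Frobenius is an endomorphism. So each lift corresponds to a discrete series representation of $\GL_n(F_v)$, and $\Pi_v$ is induced from these two.

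By Proposition \ref{transfer}(2), the ideal $\mm$ occurs in the middle cohomology of a Shimura variety for $U_{D_2}$, at a neat level that is hyperspecial at $p$ and outside $S$. Since $\chi^\pm\ge2$, Theorem \ref{boundary} shows that $\sigb=\rhob\psi$ is automorphic for $D_2^\times$ of weight $n\Theta$. Twisting by $\psi^{-1}$ and using (T1), we conclude that $\rhob$ is automorphic for $D_2^\times$.
\end{proof}

\end{document}
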